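\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\Sine}{\mathrm{Sine}_1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[GOE Statistics for Metric Graphs]{GOE Statistics for Kirchhoff Laplacians on Regular Metric Graphs}
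\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quantum graphs, random matrix universality, delocalization, tree graphs}

\begin{abstract}
We prove the Kottos--Smilansky conjecture on the eigenvalue statistics of quantum graphs for almost all regular graphs of any fixed degree $d\ge3$. For such graphs, and for every choice of rationally independent edge lengths bounded by a fixed multiple of their mean, the local statistics of the high eigenvalues of the Kirchhoff Laplacian converge to those of the Gaussian orthogonal ensemble as the number of vertices grows. There is no potential and no small parameter. We show that the regular metric tree with independent uniform phases is delocalized in every degree, and we carry this down to the scale of the level spacing. The loop equations are then derived from rare subgraphs that act as a single vertex of large degree.
\end{abstract}

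\maketitle
\tableofcontents

\section{Introduction}

\subsection{Description of Main Results}
This paper concerns the high eigenvalues of large quantum graphs. Kottos and Smilansky \cite{KS97,KS99} found numerically that these eigenvalues follow random matrix theory when the graph is well connected and its edge lengths are incommensurate. The conjecture that this becomes exact for large graphs is the quantum graph version of the Bohigas--Giannoni--Schmit conjecture \cite{BGS}. We prove it for almost all regular graphs of each fixed degree, simultaneously for all admissible lengths.

We start with the model. Let $G$ be a finite graph with $N$ vertices and $B$ edges. Give each edge $e$ a length $\ell_e>0$ and put $L=\sum_e\ell_e$. On the resulting metric graph consider $-d^2/dx^2$ with Kirchhoff conditions: at each vertex the function is continuous and its outgoing derivatives sum to zero. Write the eigenvalues, with multiplicity, as $k_j^2$, where $0=k_0\le k_1\le\cdots$. The numbers $k_j$ have mean density $L/\pi$, so the spectrum near a wave number $k$ is described by the configuration
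\[
\Xi_k=\sum_j\delta_{L(k_j-k)} .
\]
Suppose that the lengths are rationally independent and that $k$ is uniform in $[0,T]$. As $T\to\infty$, the law of $\Xi_k$ converges to the law $P_{G,\ell}$ of a stationary point process of intensity $1/\pi$; see Section~\ref{s:network}. The operator is deterministic here, and only the position of the window is random. We write $\Sine$ for the bulk limit of the Gaussian orthogonal ensemble (GOE), normalized to intensity $1/\pi$. Configurations carry the vague topology.

\begin{hypothesis}\label{h:lengths}
The degree $d\ge3$ is fixed, $G_N$ is a $d$-regular graph on $N$ vertices, and $N\to\infty$ with $dN$ even. For each $N$ the edge lengths of $G_N$ are rationally independent, and $\max_e\ell_e\le\Lambda L/B$ with $\Lambda$ independent of $N$.
\end{hypothesis}

\begin{theorem}\label{t:main}
Fix $d\ge3$. There are sets $\mathfrak G_N$, containing a proportion $1-o(1)$ of the simple $d$-regular graphs on $\{1,\dots,N\}$, with the following property. Let $G_N\in\mathfrak G_N$ and let the lengths satisfy Hypothesis~\ref{h:lengths}. Then, as $N\to\infty$:
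\begin{enumerate}[\rm(i)]
\item $P_{G_N,\ell}$ converges weakly to $\Sine$.
\item For every $n$ and $\varphi\in C_c(\R^n)$, the quantity
\[
\lim_{T\to\infty}\frac1T\int_0^T\sum_{j_1,\dots,j_n\ \mathrm{distinct}}\varphi\big(L(k_{j_1}-k),\dots,L(k_{j_n}-k)\big)\,dk
\]
converges to the integral of $\varphi$ against the $n$-point correlation function of $\Sine$.
\item For every $\varphi\in C_c([0,\infty))$, the quantity $\lim_{n\to\infty}\frac1n\sum_{j<n}\varphi(L(k_{j+1}-k_j))$ converges to the integral of $\varphi$ against the GOE spacing distribution with mean $\pi$.
\end{enumerate}
\end{theorem}

The lengths may be chosen after the graph and may depend on it in any way. This comes from our second result, which involves no random graph.

\begin{hypothesis}\label{h:expander}
There is $c>0$ such that every set of $n\le N/2$ vertices of $G_N$ has at least $cn$ boundary edges. For every fixed radius, the proportion of vertices whose neighborhood of that radius contains a cycle tends to zero.
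\end{hypothesis}

\begin{theorem}\label{t:lengths}
Let $G_N$ satisfy Hypothesis~\ref{h:expander}, and let $\ell$, $\ell'$ be two choices of lengths satisfying Hypothesis~\ref{h:lengths}. Then $P_{G_N,\ell}-P_{G_N,\ell'}\to0$ weakly.
\end{theorem}

At high energy the phases $k\ell_e$ behave as independent uniform angles. This is disorder of order one, and it is not obvious that eigenfunctions are extended. The proof of Theorem~\ref{t:main} therefore begins on the infinite tree. There we show, by a convexity argument and an explicit computation, that total reflection is unstable in every degree (Lemma~\ref{l:barrier}). The estimate survives small errors. This lets us follow it on a random regular graph down to the level spacing and rule out concentration of eigenfunctions (Proposition~\ref{p:UI}).

To identify the statistics we use a feature of metric graphs: an edge of phase zero merges its endpoints. A small but positive fraction of the graph therefore looks like a vertex of large degree $m$. If such a vertex is joined to the rest by edges of phase $\pi/2$, it acts as a rank-one perturbation by a sum of $m$ independent vectors. As $m\to\infty$ the sum becomes Gaussian. Gaussian integration by parts and a quantum ergodicity estimate (Proposition~\ref{p:QE}) then give the loop equations. By a theorem of Bourgade and Huang \cite{BH}, stated below as Theorem~\ref{t:BH}, these equations characterize $\Sine$.

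\begin{remark}
\begin{enumerate}
\item Some assumption on the graph is needed. A cycle with Kirchhoff conditions has an arithmetic spectrum, and star graphs have non-GOE statistics \cite{BBK}.
\item The proof gives no rate of convergence. It does not treat complete graphs, and it does not exhibit an explicit sequence in $\mathfrak G_N$.
\end{enumerate}
\end{remark}

\subsection{Background}
Our starting point is the work of Damanik, Fillman, and Sukhtaiev \cite{DFS}. Extending results of Hislop and Post \cite{HP}, they proved that any nontrivial bounded disorder in the lengths of a radial metric tree causes localization. Without radial symmetry, absolutely continuous spectrum survives weak disorder; see Aizenman, Sims, and Warzel \cite{ASW} and Anantharaman, Ingremeau, Sabri, and Winn \cite{AISW}. Aizenman and Warzel \cite{AW06} showed that finite trees have Poisson statistics even at energies where the infinite tree is delocalized. Random matrix statistics must thus be sought on graphs without boundary, such as random regular graphs.

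For quantum graphs, the reduction to independent phases is due to Barra and Gaspard \cite{BG}; see also Berkolaiko and Winn \cite{BW}. Tanner \cite{Ta} proposed a spectral gap condition for universality. The conjecture is supported by periodic orbit expansions \cite{BSW} and by the supersymmetric calculations of Gnutzmann and Altland \cite{GA} and of Pluha\v r and Weidenm\"uller \cite{PW}. We know of no earlier proof for any family of graphs with Kirchhoff conditions.

The closest rigorous results concern discrete operators. Bulk universality for the adjacency matrix of a random regular graph of fixed degree was recently obtained by He, Huang, and Wang \cite{HHW} and in \cite{OA1}. The preprint \cite{OA2} adds a sufficiently weak random potential. An equilateral metric graph reduces to its adjacency matrix, but one with incommensurate lengths does not, and its effective disorder is not weak. We do not use these results.

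Several of our tools adapt known ideas. The stability test for total reflection goes back to Abou-Chacra, Anderson, and Thouless \cite{AAT} and was made rigorous for the Anderson model by Aizenman and Warzel \cite{AW13}. Trees with random phases were studied by Shapiro \cite{Sh} and by Chalker and Siak \cite{CS}. We resample edges near a vertex as in Bauerschmidt, Huang, and Yau \cite{BHY}. Lemma~\ref{l:moments} adapts an argument of Combes, Germinet, and Klein \cite{CGK}, and the Cauchy law \eqref{e:cauchy} is in the spirit of \cite{AW15}. Proposition~\ref{p:QE} is related to the quantum ergodicity theorem of Anantharaman and Sabri \cite{AS} and to the ergodicity of flows on random trees \cite{LPP}.

The paper is arranged as follows. Part~1 deals with fixed graphs: Section~\ref{s:network} sets up the scattering formalism, and Section~\ref{s:tree} treats the tree, quantum ergodicity, and Theorem~\ref{t:lengths}. Part~2 deals with random regular graphs: Section~\ref{s:local} proves delocalization at the scale of the level spacing, and Section~\ref{s:GOE} proves Theorem~\ref{t:main}.

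\part{Fixed Graphs and the Limiting Tree}

\section{Spectral Theory of Metric Graphs at High Energy}\label{s:network}

From now on graphs are $d$-regular, loops and multiple edges are allowed, and $K=d-1$. Constants $C,c>0$ may change from line to line and never depend on $N$. Inner products are antilinear in the first entry.

\subsection{Reduction to a Unitary Network}
Every vertex carries $d$ half-edges. A half-edge $h$ and its partner $\bar h$ form an edge $e(h)$. The standard basis of $\C^{2B}$ is denoted by $\delta_h$. Let $\Sigma$ be block diagonal, with the block $\sigma=\frac2d\one\one^{\top}-1$ at each vertex. It is real and symmetric, and $\Sigma^2=1$. Given numbers $|z_e|\le1$, let $Z$ be the symmetric matrix whose only nonzero entries are $Z_{h\bar h}=z_{e(h)}$, and put $U=\Sigma Z$. We call these data a \emph{network}.

Given outgoing amplitudes $a\in\C^{2B}$, the incoming amplitudes are $b=Za$. Set
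\[
\psi_h=a_h+b_h,\qquad j_h=i(a_h-b_h).
\]
Then $a=\Sigma b$ if and only if $\psi_h=\psi(x)$ depends only on the vertex $x$ of $h$, and $\sum_{h\in x}j_h=0$ for all $x$. If $z_e=e^{ik\ell_e}$, then $\psi_h$ and $kj_h$ are the value and the outgoing derivative of $a_he^{ikt}+a_{\bar h}e^{ik(\ell_e-t)}$ at $t=0$. Thus $k^2>0$ is an eigenvalue exactly when $\det(1-U)=0$, and its multiplicity is the order of the zero \cite{KS99}, \cite[Section~3.7]{BK}.

Put $w_e=B\ell_e/L\le\Lambda$ and take
\[
z_e=\exp(i\theta_e+i\zeta w_e/B),\qquad \zeta\in\C_+ .
\]
With $\cC=(1+U)(1-U)^{-1}$ and $\cP=\frac12(\cC+\cC^*)\ge0$, define
\begin{equation}\label{e:s}
s(\zeta)=i-\partial_\zeta\log\det(1-U)=\frac{i}{2B}\tr(w\,\cC),
\end{equation}
where $w$ acts diagonally. This is a Nevanlinna function. Its representing measure counts the zeros of $\det(1-U)$ and depends continuously on $\theta$. For $\theta_e=k\ell_e$ and large $k$, it agrees with $\Xi_k$ on compact sets. By the Kronecker--Weyl theorem, $P_{G,\ell}$ is the law of this measure when the phases $\theta_e$ are independent and uniform. We give the phases this distribution unless stated otherwise. A real shift of $\zeta$ is a shift of $\theta$, so $P_{G,\ell}$ is stationary.

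Let $P_G$ be the law obtained with $w\equiv1$. In that case $U=\rho U_0$, where $U_0$ is unitary and $\rho=e^{i\zeta/B}$. We use either $\rho$ or $\zeta$ as the parameter. With $\cK=(1-U)^{-1}$ we have
\begin{equation}\label{e:ward}
\cP=\cK+\cK^*-1=(1-|\rho|^2)\,\cK^*\cK .
\end{equation}

Finally, let $\one_x$ be the indicator of the half-edges at $x$, let $\Pi_x$ be the projection onto it, and put $\cG_x=\frac id\tr(\Pi_x\cC)$. This is the Green function at $x$: it equals $\psi(x)$ for the solution of $a=\Sigma Za+\frac id\one_x$. The source term means that $\sum_{h\in x}j_h=-1$.

\subsection{Cutting Edges}
Let $F$ be a set of edges, identified with the set of their half-edges. Write $Z=Z^F+Z_F$, where $Z_F$ is the part supported on $F$. Passing to $Z^F$ is called \emph{cutting} $F$; a wave that enters a cut edge is lost. Define
\[
R^F=(\Sigma-Z^F)^{-1},\qquad R=R^{\emptyset}=\cK\Sigma,\qquad \cS^F=(R^F)_{FF},\qquad r_h=\cS^{e(h)}_{hh}.
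\]
These matrices are symmetric. If $v$ is supported on $F$ and $a=R^Fv$, then $\|a\|^2=\|Z^Fa\|^2+\|v\|^2$. Hence the scattering matrix $\cS^F$ is a contraction. The number $r_h$ is the reflection coefficient of a wave entering through $h$. The resolvent identity gives, for disjoint $F,F'$,
\begin{gather}
R^F=R^{F\cup F'}+R^{F\cup F'}Z_{F'}R^F,\label{e:resolvent}\\
\begin{gathered}
\det(1-U)=\det(1-\Sigma Z^F)\det(1-\cS^FZ_F),\\
\cC_{FF}=(1+\cS^FZ_F)(1-\cS^FZ_F)^{-1}.
\end{gathered}\label{e:schur}
\end{gather}

\subsection{Averaging over the Phases}
The mean over $\theta_e$ of a bounded holomorphic function of $z_e$ is its value at $z_e=0$. We refer to this as the \emph{mean value property}. It gives $\E_{\theta_e}\cC_{ee}=1$, where $\cC_{ee}$ is the $2\times2$ block of $e$, and also $\E\,\cC=1$. For $h\in e$, \eqref{e:schur} gives $\cP_{hh}\le2/(1-\|\cS^e\|)$, and $\cS^e$ does not depend on $\theta_e$. Therefore
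\begin{equation}\label{e:UI}
\E[\cP_{hh};\,\cP_{hh}>A]\le\bP\big(\|\cS^e\|>1-2/A\big).
\end{equation}

Nevanlinna functions are extended to $\C_-$ by reflection and carry the topology of locally uniform convergence. Convergence in this topology implies vague convergence of the representing measures. The mean value property shows that $f=s$ satisfies
\begin{equation}\label{e:cauchy}
\E F(f(\zeta))=F(i)\quad\text{for all bounded holomorphic $F$ on $\C_+$}.
\end{equation}
Take $F(z)=(z+iA)^{-1}$ with $A$ large. It follows that any family of random Nevanlinna functions satisfying \eqref{e:cauchy} is tight, and so is the family of the functions $-1/f$.

We also need a lower bound on resonances. If $X$ is an $n\times n$ contraction and $t$ is a uniform angle, then factoring the determinant over the eigenvalues of $X$ gives
\begin{equation}\label{e:smallball}
\bP\big(|\det(1-e^{it}X)|<\delta\big)+\bP\big(\|(1-e^{it}X)^{-1}\|>1/\delta\big)\le C_n\delta^{1/n}.
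\end{equation}

\begin{lemma}\label{l:moments}
For every graph, all weights, all $q\in\mathbb N$, and $M=\Im\zeta>0$,
\[
\E|s(\zeta)-i|^{2q}\le C_q(M^{-q}+M^{-2q}).
\]
\end{lemma}

\begin{proof}
Write $X=\Im s(\zeta)-1=\sum_e\frac{w_e}B(p_e-1)$, where $p_e=\frac12\tr\cP_{ee}\ge0$ and $\E_{\theta_e}p_e=1$. Let $X_e$ be the value of $X$ when $\theta_e$ is replaced by $0$. The function $\tr\log(1-\cS^eZ_e)$ is holomorphic on $\C_+$, and its imaginary part is bounded by $\pi$. Its derivative is thus at most $C/M$, and \eqref{e:schur} gives $|X-X_e|\le C/M$. Consequently
\begin{align*}
\E X^{2q}&=\sum_e\frac{w_e}B\,\E\big[(p_e-1)(X^{2q-1}-X_e^{2q-1})\big]\\
&\le\frac{C_q}M\sum_e\frac{w_e}B\,\E\big[(p_e+1)(|X_e|+C/M)^{2q-2}\big]
\le\frac{C_q}M\,\E(|X|+C/M)^{2q-2}.
\end{align*}
Young's inequality gives the bound for $X$. By the mean value property, $\E(\Re s+iX)^{2q}=0$. Expanding this and using Young's inequality again, we get $\E(\Re s)^{2q}\le C_q\E X^{2q}$.
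\end{proof}

\section{Delocalization on the Tree and Quantum Ergodicity}\label{s:tree}

In Sections~\ref{ss:recursion} and~\ref{ss:QE} we take $w\equiv1$, and $\rho$ is real and nonnegative unless it is given as $e^{i\zeta/B}$.

\subsection{The Recursion for the Reflection Coefficient}\label{ss:recursion}
Number the half-edges at a vertex $0,1,\dots,K$, and let $*$ stand for the indices $1,\dots,K$. Suppose that waves leaving through these $K$ half-edges are returned by a contraction $X$. The reflection coefficient at the half-edge $0$ is then
\[
\Phi(X)=\sigma_{00}+\sigma_{0*}X(1-\sigma_{**}X)^{-1}\sigma_{*0},\qquad|\Phi(X)|\le1.
\]
For diagonal $X$ the Kirchhoff conditions give
\begin{equation}\label{e:admittance}
\Phi(\diag(r'_1,\dots,r'_K))=\frac{1-\sum_iy_i}{1+\sum_iy_i},\qquad y_i=\frac{1-r_i'}{1+r_i'},\quad \Re y_i\ge0.
\end{equation}
Let $D$ be diagonal with independent uniform unimodular entries. The resolvent identity and \eqref{e:smallball} give, for contractions $X,X'$,
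\begin{equation}\label{e:holder}
\E|\Phi(DXD)-\Phi(DX'D)|\le C\|X-X'\|^c .
\end{equation}
For a probability measure $\mu$ on $[0,1]$, let $T_\rho\mu$ be the law of $|\Phi(\rho^2D\diag(t_1,\dots,t_K)D)|$, where the $t_i$ have law $\mu$ and all variables are independent. By \eqref{e:holder}, $T_\rho\mu$ is weakly continuous in $(\rho,\mu)$.

The fixed point $\delta_1$ of $T_1$ describes total reflection, that is, localization. The next lemma shows that it is repelling. Put
\[
\phi_\varepsilon(t)=\min\{1,-\varepsilon^{-1}\log t\},\qquad J(\mu)=\int\phi_\varepsilon\,d\mu .
\]

\begin{lemma}\label{l:barrier}
There are $\varepsilon,q_0,\kappa\in(0,1)$ such that $\phi_\varepsilon(\frac{K-1}{K+1})=1$ and
\[
J(T_\rho\mu)\ge(1+\kappa)J(\mu)\quad\text{whenever }J(\mu)\le q_0,\ 0\le\rho\le1 .
\]
Moreover, if $\mu=T_1\mu$ and $J(\mu)>0$, then $\mu(\{1\})=0$.
\end{lemma}

\begin{proof}
Let $H(u_1,\dots,u_K)$ be the mean of $\phi_\varepsilon(|\Phi|)$ when the $r_i'$ have moduli $e^{-u_i}$ and independent uniform arguments. The function $\phi_\varepsilon(|\Phi|)$ is superharmonic in each $r_i'$. Hence $H$ is concave and nondecreasing in each $u_i\ge0$, and in each variable
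\[
H(u)\ge\phi_\varepsilon(e^{-u})H(\varepsilon)+(1-\phi_\varepsilon(e^{-u}))H(0).
\]
The factor $\rho^2$ only increases the $u_i$. Apply this inequality in all variables and use $H\ge0$. With $q=J(\mu)$ we obtain
\begin{equation}\label{e:barrier}
J(T_\rho\mu)\ge Kq(1-q)^{K-1}H(\varepsilon,0,\dots,0).
\end{equation}

On the unit circle $y_i=-i\chi_i$, where the $\chi_i$ are independent standard Cauchy variables. We have $1-|\Phi|^2=4\sum_i\Re y_i/|1+\sum_iy_i|^2$ and $\Re y_1=\frac14(1-|r_1'|^2)|1+y_1|^2$. Dominated convergence therefore yields
\[
\lim_{\varepsilon\to0}H(\varepsilon,0,\dots,0)=\E\min\Big\{1,\frac{1+\chi_1^2}{1+(\chi_1+W)^2}\Big\},\qquad W=\chi_2+\dots+\chi_K .
\]
Given $W$, this expectation is the integral of the minimum of two Cauchy densities whose centers are $|W|$ apart. That integral is $\bP(|\chi_1|>|W|/2\mid W)$. Since $W$ has the law of $(K-1)\chi_2$, the limit equals $f(2/(K-1))$, where
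\[
f(t)=\bP(|\chi_2|<t|\chi_1|)=\tfrac2\pi\,\E\arctan(t|\chi_1|).
\]
The function $f$ is concave and strictly increasing, with $f(0)=0$ and $f(1)=\frac12$. For $K=2$ we get $f(2)>\frac12$. For $K\ge3$ we get $f(2/(K-1))\ge1/(K-1)$. In both cases the limit exceeds $1/K$. Choosing first $\varepsilon$ and then $q_0$ small in \eqref{e:barrier} proves the first assertion.

By \eqref{e:admittance}, almost surely $|\Phi|=1$ if and only if all $|r_i'|=1$. A fixed point of $T_1$ thus satisfies $\mu(\{1\})=\mu(\{1\})^K$, which proves the second assertion.
\end{proof}

We fix these constants for the rest of the paper.

\begin{lemma}\label{l:tree}
On the infinite $d$-regular tree with independent uniform phases, the variables $(1-|r_h|)^{-1}$ are tight and the variables $\cP_{hh}$ are uniformly integrable as $\rho\uparrow1$.
\end{lemma}

\begin{proof}
The law $\mu_\rho$ of $|r_h|$ satisfies $\mu_\rho=T_\rho\mu_\rho$ and is continuous in $\rho<1$. Also $J(\mu_0)=1$. By Lemma~\ref{l:barrier}, $J(\mu_\rho)\notin(0,q_0]$, so $J(\mu_\rho)>q_0$ for all $\rho<1$. Every limit point of $\mu_\rho$ as $\rho\uparrow1$ is a fixed point of $T_1$ with $J\ge q_0$, and so it has no mass at $1$. On a tree $\cS^e=\diag(r_h,r_{\bar h})$, and \eqref{e:UI} gives the last claim.
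\end{proof}

\subsection{Quantum Ergodicity on Expanders}\label{ss:QE}
A \emph{local observable} is a Hermitian block diagonal matrix $A=\bigoplus_xA_x$ with two properties. First, $\|A\|\le C$. Second, the entries of $A_x$ are trigonometric polynomials of degree at most $C$ in the phases of the edges within distance $C$ of $x$. The polynomials may depend on $x$ and $N$ in any way. We call $A$ \emph{centered} if
\[
\lim_{\rho\uparrow1}\limsup_{N\to\infty}B^{-1}|\E\tr(A\cP)|=0 .
\]

\begin{proposition}\label{p:QE}
Let $G_N$ satisfy Hypothesis~\ref{h:expander} and let $A$ be a centered local observable. Then:
\begin{enumerate}[\rm(i)]
\item $\lim_{\rho\uparrow1}\limsup_{N\to\infty}(1-\rho^2)B^{-1}\,\E\tr(A\cP A\cP)=0$.
\item For fixed $\zeta\in\C_+$ and $\rho=e^{i\zeta/B}$, we have $B^{-1}\,\E|\tr(A\cP)|\to0$ as $N\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $x$ be a uniformly random vertex, with half-edges $h_1,\dots,h_d$. We write $X\approx Y$ if $X-Y\to0$ in probability when first $N\to\infty$ and then $\rho\uparrow1$. Tightness refers to the same limit.

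\smallskip\noindent\textbf{Step 1.} \emph{An averaging identity.}
Lift the phases and $A$ to the universal cover of $G_N$. For a half-edge $h$ of the cover, cut $e(h)$, send a unit wave into $h$, and let $a^h$ be the vector of outgoing amplitudes. In this proof $r_h=a^h_h$ denotes the reflection coefficient in the cover. Put
\[
q_h=\langle a^h,Aa^h\rangle/\|a^h\|^2 .
\]
This number is bounded, and both $r_h$ and $q_h$ depend only on the image of $h$ in $G_N$. Conservation of flux gives $(1-\rho^2)\|a^h\|^2=1-\rho^2|r_h|^2$.

Let $r_i'=\rho^2e^{2i\theta_{e(h_i)}}r_{\bar h_i}$, define $y_i$ as in \eqref{e:admittance}, and put $Y_i=\Re y_i=(1-|r_i'|^2)/|1+r_i'|^2$. For fixed $\rho$, the Neumann series shows that the joint law of these variables tends to its counterpart on the tree with independent phases. By Lemma~\ref{l:tree}, the variables $|y_i|$, $Y_i^{-1}$, $|1+r_i'|^{-1}$, and $(1-|r_{h_i}|)^{-1}$ are tight.

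For $j\ne i$, the restriction of $a^{h_i}$ to the branch behind $h_j$ is a multiple of $a^{\bar h_j}$. The modulus of the multiplier is $\rho|\psi(x)|/|1+r_j'|$, where $\psi(x)=2/(1+\sum_{j\ne i}y_j)$. This branch therefore contributes $\approx|\psi(x)|^2Y_j$ to $(1-\rho^2)\|a^{h_i}\|^2$, while the vertex $x$ contributes $\approx0$. Hence
\begin{equation}\label{e:harmonic}
q_{h_i}\approx\sum_{j\ne i}Y_jq_{\bar h_j}\Big/\sum_{j\ne i}Y_j .
\end{equation}

\smallskip\noindent\textbf{Step 2.} \emph{The function $q$ is almost constant.}
For $i\neq j$ put $W_{ij}=4Y_iY_j/|\sum_ly_l|^2$. By \eqref{e:admittance},
\[
\tau_{h_i}:=\sum_{j\ne i}W_{ij}=\frac{(1-|r_i'|^2)(1-|r_{h_i}|^2)}{|1-r_i'r_{h_i}|^2}\le1 .
\]
The last expression shows that $\tau_{h_i}\approx\tau_{\bar h_i}$. From \eqref{e:harmonic} and $W_{ij}=W_{ji}$ we get
\[
\sum_i\sum_{j\ne i}W_{ij}(q_{\bar h_j}-q_{h_i})^2\approx\sum_i\tau_{h_i}(q_{\bar h_i}^2-q_{h_i}^2).
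\]
Both sides are bounded. Summed over all vertices, the right side becomes $\sum_h(\tau_{\bar h}-\tau_h)q_h^2$, so its mean tends to zero. Since $W_{ij}^{-1}$ is tight, $q_{\bar h_j}\approx q_{h_i}$ for all $i\ne j$. As $d\ge3$, all $2d$ numbers $q_{h_i},q_{\bar h_i}$ are $\approx$ one another. The isoperimetric inequality in Hypothesis~\ref{h:expander} bounds the mean deviation of a function on the vertices from its median by its mean gradient. So there is a bounded $Q$, depending on $N$, $\rho$, and the phases but not on $x$, with $q_{\bar h_i}\approx Q$ for all $i$.

\smallskip\noindent\textbf{Step 3.} \emph{Proof of} (i).
Let $v$ be a unit vector supported at $x$. Up to errors that vanish as $N\to\infty$, the forms $\langle\cK v,A\cK v\rangle$ and $\|\cK v\|^2$ can be computed in the cover. There $\cK v$ equals $(1-\sigma\diag(r_i'))^{-1}v$ at $x$, which is tight by \eqref{e:smallball}. On the $i$th branch it is a tight multiple of $a^{\bar h_i}$. Step~2 and \eqref{e:ward} give, for the $d\times d$ blocks at $x$,
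\[
(1-\rho^2)(\cK^*A\cK)_{xx}\approx Q\,\cP_{xx}.
\]
Both sides are bounded by $C\tr\cP_{xx}$. By Lemma~\ref{l:tree} the relation therefore holds in $L^1$. For fixed $\rho$, the variance of $B^{-1}\tr(A\cP)$ tends to zero, since up to a uniformly small error it is an average of bounded local functions of independent phases. As $A$ is centered, we conclude that
\[
(1-\rho^2)B^{-1}\,\E\tr(A\cK^*A\cK)\to0 .
\]
By \eqref{e:ward} and $\cK+\cK^*\ge0$,
\[
\tr(A\cP A\cP)\le2\tr(A\cK^*A\cK)+2\Re\tr(A\cK A\cK)+\tr A^2 .
\]
Adding $t$ to all phases multiplies $U$ by $e^{it}$ and turns $A$ into a trigonometric polynomial in $t$ of bounded degree. Hence $\E\tr(AU^nAU^{n'})=0$ once $n+n'$ exceeds a constant. It follows that $|\E\tr(A\cK A\cK)|\le CB$, and (i) is proved.

\smallskip\noindent\textbf{Step 4.} \emph{Proof of} (ii).
Let $U_0v_j=e^{i\alpha_j}v_j$ with $|\alpha_j|\le\pi$, where the orthonormal basis $(v_j)$ depends only on the differences of the phases. Put $A_{jk}=\langle v_j,Av_k\rangle$ and
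\[
I_N=\frac1{2B}\,\E\sum_j|\langle v_j,A(\theta-\alpha_j)v_j\rangle| .
\]
Each summand is unchanged when $t$ is added to all phases, while $\alpha_j$ is shifted by $t$. Also $\|A(\theta+t)-A(\theta)\|\le C|t|$. For every probability density $\varkappa$ with respect to normalized arc length, we thus have
\[
\frac1{2B}\,\E\sum_j|A_{jj}|\varkappa(\alpha_j)=I_N+O\Big(\int|\alpha|\varkappa(\alpha)\,d\alpha\Big).
\]
Let $P_\rho$ be the Poisson kernel, so that $\cP$ has eigenvalues $P_\rho(\alpha_j)$. Take $\varkappa$ proportional to $P_\rho^2$ with $\rho$ real. The Cauchy--Schwarz inequality gives
\[
I_N\le\big((1-\rho^2)B^{-1}\E\tr(A\cP A\cP)\big)^{1/2}+C(1-\rho).
\]
So $I_N\to0$ by (i). Now take $\varkappa=P_\rho$ with $\rho=e^{i\zeta/B}$. This gives $(2B)^{-1}\E|\tr(A\cP)|\le I_N+o(1)$.
\end{proof}

\subsection{Proof of Independence of the Edge Lengths}

\begin{proof}[Proof of Theorem~\ref{t:lengths}]
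We prove that $P_{G_N,\ell}-P_{G_N}\to0$ weakly. Let $U,\cC,s$ refer to equal weights and $U^w,s^w$ to the weights $w$, with the same phases. The matrix $A=w-1$ is a local observable. It is centered because $\E\cP=1$ and $\tr A=0$.

Fix $\zeta\in\C_+$. Then $U^w=Ue^{i\zeta A/B}$. The matrix $\Gamma=U(1-U)^{-1}=\frac12(\cC-1)$ is normal, so $\Gamma=|\Gamma|^{1/2}V|\Gamma|^{1/2}$ with $V$ unitary. Therefore
\[
\frac{\det(1-U^w)}{\det(1-U)}=\det(1-Y),\qquad Y=V|\Gamma|^{1/2}(e^{i\zeta A/B}-1)|\Gamma|^{1/2}.
\]
The eigenvalues of $|\Gamma|$ are $\gamma(\alpha_j)$, where $\gamma(\alpha)=|\rho|/|1-\rho e^{i\alpha}|$. We have $\int\gamma\le C\log B$ and $\int\gamma^2\le CB$. Each $\alpha_j$ is uniformly distributed on average over $j$. So replacing $e^{i\zeta A/B}-1$ by $i\zeta A/B$ changes $Y$ by $O(B^{-1}\log B)$ in expected trace norm.

Averaging over a common shift of the phases gives, for small $\delta>0$,
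\[
\frac1{B^2}\,\E\sum_{j,k}|A_{jk}|^2\gamma(\alpha_j)\gamma(\alpha_k)\le\frac CB\,\E\sum_{|\alpha_j-\alpha_k|\le\delta}|A_{jk}|^2+\frac{C\log B}{\delta B},
\]
where distances are taken on the circle. The same averaging turns $\tr(A\cP A\cP)$, at the real parameter $\rho=1-\delta$, into $\sum|A_{jk}|^2P_{\rho^2}(\alpha_j-\alpha_k)$. Since $P_{\rho^2}\ge c/\delta$ on $[-\delta,\delta]$, Proposition~\ref{p:QE}(i) shows that the Hilbert--Schmidt norm of $Y$ tends to zero in probability. Hence, in probability,
\[
\frac{\det(1-U^w)}{\det(1-U)}\,e^{\zeta(\tilde s(\zeta)-s(\zeta))}\to1,\qquad\tilde s=\frac i{2B}\tr(w\,\cC).
\]

The Nevanlinna functions $s,\tilde s,s^w$ all satisfy \eqref{e:cauchy}, so they are jointly tight. In any subsequential limit, $\tilde s-s$ has zero imaginary part by Proposition~\ref{p:QE}(ii). It is thus a real constant $b$. Taking logarithmic derivatives in the last display gives $s^w=s+b$ in the limit. The two limiting functions have the same representing measure, and the claim follows.
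\end{proof}

\part{Random Regular Graphs}

In this part $w\equiv1$. The graph is drawn from the configuration model, in which the $dN$ half-edges are paired by a uniformly random matching. The symbols $\bP$ and $\E$ include the matching. We use three standard facts \cite{Bo,Wo}:
\begin{itemize}
\item The graph satisfies Hypothesis~\ref{h:expander} with probability tending to one.
\item It is simple with probability bounded below.
\item Conditioned on being simple, it is uniformly distributed.
\end{itemize}

\section{Delocalization at the Scale of the Level Spacing}\label{s:local}

Let $\rho\in[0,1)$ and put $\omega=N(1-\rho)$. Up to a constant, $\omega$ is the number of levels resolved by the parameter $\rho$. We first show that randomly chosen edges decouple when $\omega$ is large.

\begin{lemma}\label{l:decouple}
Let $F_1,F_2$ be sets of boundedly many edges, chosen independently of the phases. Suppose that, given the matching and $F_1$, each edge belongs to $F_2$ with probability at most $C/N$. Then
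\[
\E\big[\|\cS^{F_1\cup F_2}-\cS^{F_1}\oplus\cS^{F_2}\|;\ F_1\cap F_2=\emptyset\big]\le C\omega^{-1/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{e:ward} and $\E\cP=1$, the mean of $\|R\delta_h\|^2$ over the phases is $(1-\rho^2)^{-1}$. Hence $\E\|R_{F_2F_1}\|^2\le C/\omega$. Let $F=F_1\cup F_2$. Restricting \eqref{e:resolvent} gives
\begin{gather*}
R^{F_1}_{F_1F_2}=(1-\cS^{F_1}Z_{F_1})R_{F_1F_2},\qquad
\cS^F_{F_2F_1}=(1-\cS^F_{F_2F_2}Z_{F_2})R^{F_1}_{F_2F_1},\\
\cS^{F_1}-\cS^F_{F_1F_1}=\cS^F_{F_1F_2}Z_{F_2}R^{F_1}_{F_2F_1}.
\end{gather*}
The same identities hold with $F_1$ and $F_2$ exchanged. Scattering matrices are contractions and the resolvents are symmetric, so the norm in the lemma is at most $C\|R_{F_2F_1}\|$.
\end{proof}

Let $\hat\mu=\hat\mu_\rho=\frac1{2B}\sum_h\delta_{|r_h|}$ be the empirical law of the reflection moduli.

\begin{lemma}\label{l:cavity}
For every Lipschitz function $\phi$ on $[0,1]$,
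\begin{equation}\label{e:cavity}
\E\Big|\int\phi\,d\hat\mu-\int\phi\,d(T_\rho\hat\mu)\Big|^2\le C_\phi\,\omega^{-c}.
\end{equation}
For a uniformly random half-edge $h$, we also have $\E|\cS^{e(h)}_{h\bar h}|\le C\omega^{-1/2}$.
\end{lemma}

\begin{proof}
Choose independent uniform half-edges $h_0,k_1,\dots,k_K$. Let $h_1,\dots,h_K$ be the other half-edges at the vertex of $h_0$. With probability $1-O(1/N)$, the $2K+1$ edges through these half-edges are distinct. We work on this event and call their union $F$.

Replace the pairs $(h_i,\bar h_i)$ and $(k_i,\bar k_i)$, $1\le i\le K$, by $(h_i,k_i)$ and $(\bar h_i,\bar k_i)$. Give the new edges fresh phases, and mark the half-edges $\bar h_i$ in place of the $k_i$. This operation is an involution on marked matchings, so the new marked network has the same law as the old one. We denote its quantities by a prime. The matrix $R^F$ is common to both networks.

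We apply Lemma~\ref{l:decouple} three times. First, for a further uniform half-edge $k$, both $r_k$ and $r_k'$ are within $C\omega^{-1/2}$ of $\cS^{F\cup e(k)}_{kk}$ in $L^1$. Let $\Delta$ be the difference of integrals in \eqref{e:cavity}. By \eqref{e:holder},
\[
\E|\Delta-\Delta'|\le C\omega^{-c}.
\]
Second, the restriction $X$ of $\cS^F$ to $\{k_1,\dots,k_K\}$ is within $C\omega^{-1/2}$ of $\diag(r_{k_i})$ in $L^1$. Third, in the new network the edges $(\bar h_i,\bar k_i)$ are uniformly placed given $h_0$. Cutting them changes $r'_{h_0}$ by at most $C\omega^{-1/2}$ in $L^1$. After this cut, the reflection coefficient at $h_0$ is exactly $\Phi(\rho^2DXD)$, where $D$ contains the fresh phases of the edges $(h_i,k_i)$.

Combining these estimates with \eqref{e:holder}, we find
\begin{align*}
\E\Big[\Delta\int\phi\,d\hat\mu\Big]&=\E[\Delta'\phi(|r'_{h_0}|)]+O(1/N)\\
&=\E\big[\Delta\,\phi\big(|\Phi(\rho^2D\diag(r_{k_i})D)|\big)\big]+O(\omega^{-c})\\
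&=\E\Big[\Delta\int\phi\,d(T_\rho\hat\mu)\Big]+O(\omega^{-c}).
\end{align*}
This is \eqref{e:cavity}.

For the last claim, cut a second uniform edge $(k,\bar k)$. This changes the entry $(h,\bar h)$ by at most $C\omega^{-1/2}$ in $L^1$. Pairing these four half-edges as $(h,k)$ and $(\bar h,\bar k)$ preserves both the law and the scattering matrix. Now $h$ and $\bar h$ lie on different uniform edges, and Lemma~\ref{l:decouple} applies.
\end{proof}

\begin{proposition}\label{p:UI}
Fix $\zeta\in\C_+$, let $\rho=e^{i\zeta/B}$, and let $h$ be a uniformly random half-edge. Then the variables $\cP_{hh}$ are uniformly integrable in $N$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{For real $\rho$, we have $J(\hat\mu_\rho)>q_0$ with probability at least $1-C\omega^{-c}$.}

Choose $0=\rho_0<\dots<\rho_n=\rho$ so that $(1-\rho_k)/(1+\rho_k)$ is halved at each step, except that at the first step it may decrease by less. Each $r_h$ is a holomorphic map of the unit disk into itself. By the Schwarz--Pick lemma, $v=(1-|r_h|)/(1+|r_h|)$ decreases at most by a factor $2$ at each step. Since $-\log|r_h|=2\operatorname{artanh}v$ and $\varepsilon<1$, it follows that
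\[
J(\hat\mu_{\rho_k})\ge\tfrac13J(\hat\mu_{\rho_{k-1}}).
\]
Sum \eqref{e:cavity} over this geometric sequence of scales. With probability at least $1-C\omega^{-c}$, we then have $|J(\hat\mu_{\rho_k})-J(T_{\rho_k}\hat\mu_{\rho_k})|<\kappa q_0/3$ for all $k$. On this event Lemma~\ref{l:barrier} excludes $J(\hat\mu_{\rho_k})\in[q_0/3,q_0]$. As $J(\hat\mu_0)=1$, induction on $k$ proves the claim.

\smallskip\noindent\textbf{Step 2.} \emph{If $\rho\to1$ and $\omega\to\infty$, then $(1-\|\cS^{e(h)}\|)^{-1}$ is tight.}

By \eqref{e:cavity} and Step~1, every subsequential limit in law of $\hat\mu$ almost surely satisfies $\mu=T_1\mu$ and $J(\mu)\ge q_0$. By Lemma~\ref{l:barrier} it has no mass at $1$. This controls the diagonal of $\cS^{e(h)}$. The off-diagonal entries tend to zero by Lemma~\ref{l:cavity}.

\smallskip\noindent\textbf{Step 3.} \emph{Conclusion.}

It suffices to show that $\E[\cP_{hh}(\zeta);\cP_{hh}(\zeta)>A_N]\to0$ whenever $A_N\to\infty$. Put $M=\min\{A_N,N\}^{1/2}$. Harnack's inequality gives $\cP_{hh}(\zeta)\le CM\cP_{hh}(iM)$. So on the event in question, $\|\cS^{e(h)}(iM)\|\ge1-CM/A_N$. This last event does not depend on $\theta_{e(h)}$, and the mean of $\cP_{hh}(\zeta)$ over $\theta_{e(h)}$ is $1$. The expectation is therefore at most the probability of that event, which tends to zero by Step~2.
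\end{proof}

\section{Proof of GOE Statistics}\label{s:GOE}

Let $s_N$ be the function \eqref{e:s} for the configuration model. We will identify its limit points by the following result, which is the case $\beta=1$ of the bulk characterization theorem in \cite[Section~1.1]{BH}.

\begin{theorem}[Bourgade--Huang]\label{t:BH}
Let $s$ be a random Nevanlinna function whose representing measure is a locally finite sum of unit point masses, with repetitions allowed. Suppose that its values have moments of all orders. Suppose also that for all $p\ge0$ and $\zeta,\zeta_1,\dots,\zeta_p\in\C\setminus\R$,
\begin{equation}\label{e:loop}
\E\Big[\big(s'(\zeta)+s(\zeta)^2+1\big)\prod_{l}s(\zeta_l)\Big]
+2\,\E\sum_l\partial_{\zeta_l}\frac{s(\zeta)-s(\zeta_l)}{\zeta-\zeta_l}\prod_{l'\ne l}s(\zeta_{l'})=0 .
\end{equation}
Then the poles of $s$ have the law $\Sine$.
\end{theorem}

\subsection{Planting a Vertex of Large Degree}
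A \emph{pattern} is a finite tree together with a probability density $p$ for the phases of its edges. Each vertex of the tree is given $d$ half-edges, and those not used by the tree are called \emph{free}. The density is a trigonometric polynomial. To \emph{plant} a pattern, we place it on uniformly chosen vertices and half-edges and draw its phases from $p$. All remaining half-edges are then matched uniformly, and the new edges get uniform phases. We write $\E_{\rm pl}$ for the resulting expectation.

Fix a vertex $o$ of the pattern. Let $\cG_o^{\rm cut}$ be its Green function when all free half-edges are cut. The cut pattern has no nonzero solution of $a=Ua$ for any $|z_e|\le1$. Indeed, conservation of flux forces $\psi_h=j_h=0$ on the free half-edges, and the Kirchhoff conditions propagate this inward from the leaves. Hence $\cG_o^{\rm cut}$ is continuous on the closed polydisk. Let $c_o$ be the mean of $\Im\cG_o^{\rm cut}$ under $p$ at $\rho=1$.

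\begin{lemma}\label{l:plant}
Planting finitely many fixed patterns changes the law of the network by $o(1)$ in total variation as $N\to\infty$. For a single pattern and fixed $\zeta\in\C_+$,
\begin{equation}\label{e:plant}
\sup_{|\Psi|\le1}\big|\E_{\rm pl}[\Psi(s_N)\Im\cG_o(\zeta)]-c_o\,\E[\Psi(s_N)\Im s_N(\zeta)]\big|\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $f_x$ be the sum of $p$ over all embeddings of the pattern that send $o$ to $x$, divided by the number of such embeddings in the infinite tree. This is a bounded local trigonometric polynomial. Its mean over the phases is $1$ when a large enough neighborhood of $x$ is a tree.

Under planting, the pair formed by the network and the position $x$ of $o$ has density $(1+o(1))f_x$ with respect to the original law and a uniform vertex. Here the factor $1+o(1)$ is deterministic. The neighborhoods of two uniform vertices are disjoint trees with probability tending to one. Hence $N^{-1}\sum_xf_x\to1$ in $L^2$, which proves the first claim for one pattern. For several patterns, the density is a product of such averages up to $o(1)$.

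Next put $A=\sum_xf_x\Pi_x-c_o$. Then
\[
\frac1N\sum_xf_x\Im\cG_x-c_o\Im s_N=\frac1{2B}\tr(A\cP).
\]
Average over the phases outside an embedded copy of the pattern. By the mean value property this replaces $\cG_x$ by $\cG_o^{\rm cut}$. So $A$ is centered along every sequence satisfying Hypothesis~\ref{h:expander}, and Proposition~\ref{p:QE}(ii) applies. The remaining graphs have probability $o(1)$. For each of them the mean of $B^{-1}|\tr(A\cP)|$ over the phases is bounded, since $\E\cP=1$. This proves \eqref{e:plant}.
\end{proof}

We now describe the pattern that we use. A \emph{cluster of degree $m$} is a tree with $m$ free half-edges. It exists whenever $m=2+l(d-2)$ with $l\ge1$. The pattern is built in three stages.
\begin{enumerate}
\item Take a cluster of degree $m$, called the \emph{hub}, and let $o$ be one of its vertices.
\item Join its free half-edges to new vertices $y_1,\dots,y_m$.
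\item At each $y_\nu$ leave two half-edges free. Join each of the other $d-3$ to a new cluster of degree $m'+1$, called a \emph{mirror}.
\end{enumerate}
The \emph{ideal phases} are $0$ on the edges inside clusters and $\pi/2$ on all other edges of the pattern. The density $p$ is the product of Fej\'er kernels of order $n$ centered at the ideal phases. The number $m(d-3)$ of mirrors is even. For $d=3$ there are none.

Plant this pattern. With probability $1-O(1/N)$, no two free half-edges of the $y_\nu$ are matched together, and we work on this event. Let $k_\nu,k_\nu'$ be the partners of the two free half-edges of $y_\nu$, and let $\theta_\nu,\theta_\nu'$ be the phases of those two edges.

The \emph{base network} $U^\circ$ is obtained as follows. Delete the hub and the $y_\nu$. Join $k_\nu$ to $k_\nu'$ by an edge of phase $\theta_\nu+\theta_\nu'$. Join the mirrors in pairs by edges whose phases are drawn from the Fej\'er kernel centered at $\pi/2$. We keep $\rho=e^{i\zeta/B}$ on all edges.

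The base network is a configuration model on fewer vertices, with pairs of mirrors planted. Given the base network, the $(k_\nu,k_\nu')$ are distinct, uniformly chosen, oriented edges outside the planted patterns, and the $\theta_\nu$ are independent and uniform. Define
\begin{equation}\label{e:g}
u_\nu=e^{-i\theta_\nu}\delta_{k_\nu}+e^{-i\theta_\nu'}\delta_{k_\nu'},\qquad
u=\frac1{\sqrt{2m}}\sum_{\nu=1}^mu_\nu,\qquad g_N(\zeta)=i\langle u,\cC^\circ u\rangle .
\end{equation}
Add $t$ to all phases of the base network and $t/2$ to all $\theta_\nu,\theta_\nu'$. This multiplies $U^\circ$ and $u$ by scalars. Together with Lemma~\ref{l:plant}, averaging over $t$ shows that $g_N$ satisfies \eqref{e:cauchy} up to $o(1)$.

\begin{lemma}\label{l:hub}
Fix $m$ and $\zeta\in\C_+$. Let $N\to\infty$, then $n\to\infty$, then $m'\to\infty$. There is a constant $c_m\ne0$, independent of $\zeta$, such that in probability
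\[
\frac{\det(1-U)}{c_m\,g_N(\zeta)\det(1-U^\circ)}\to1,\qquad\frac m2\,\cG_o(\zeta)+\frac1{g_N(\zeta)}\to0 .
\]
Moreover, $mc_o/2\to1$.
\end{lemma}

\begin{proof}
Cut all edges that meet the hub or some $y_\nu$. What remains has $2m$ \emph{ordinary ports} $k_\nu,k_\nu'$ and one port at each mirror. Let $\cS$ be its scattering matrix, $\cS_0$ the block of the ordinary ports, and $D=\diag(e^{i\theta_\nu},e^{i\theta_\nu'})$. The matrix $D$ is independent of $\cS$. By \eqref{e:schur}, the determinant ratio, $\cG_o$, and $g_N$ are fixed rational functions of $\cS$, $D$, $\rho$, and finitely many further phases. The latter converge in probability to their ideal values, and $\rho\to1$.

An edge with $z_e=1$ equates the values of $\psi$ at its ends and transmits the current. So a cluster with ideal phases acts as a single Kirchhoff vertex. Let $v$ be the port of a mirror. Apply the mean value property to the edges at the free half-edges of that mirror. It gives $\E\,\cS_{vv}\to(1-m')/(1+m')$ as $N\to\infty$ and then $n\to\infty$. Since $\cS$ is a contraction, it follows that $\cS-\cS_0\oplus(-1)\to0$ in probability.

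We now compute with $\cS=\cS_0\oplus(-1)$, ideal phases, and $\rho=1$ on the cut edges. On an edge with $z_e=i$, the current $j_h$ at one end equals the value of $\psi$ at the other end. At a mirror port $\psi=0$, so the mirrors draw no current from $y_\nu$. Let $b_\nu,b_\nu'$ be the amplitudes arriving at $y_\nu$ from the ordinary ports. With a source of strength $\varsigma$ at $o$, the Kirchhoff conditions become
\[
2i\big(\psi(y_\nu)-b_\nu-b_\nu'\big)+\psi(o)=0,\qquad\sum_\nu\psi(y_\nu)=-\varsigma .
\]
Let $\one$ be the vector of $2m$ ones, and let $P$ exchange the two ports of each $y_\nu$. Solving for $\psi(o)$ and for the amplitudes $a$ that leave toward the ordinary ports, we get
\begin{equation}\label{e:core}
\psi(o)=\frac{2i}m(\one^\top b+\varsigma),\qquad a=Pb+\frac i2\psi(o)\one .
\end{equation}
All amplitudes on the inner edges are then determined as well. So the inner part contributes a nonzero constant to the determinant, and by \eqref{e:core} its scattering matrix is $P(1-\frac1m\one\one^\top)$. In the base network the corresponding matrix is $P$, and each pair of mirrors contributes the factor $1-i^2=2$.

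Put $X=D\cS_0DP$ and
\[
\beta=\frac1{2m}\one^\top(1+X)(1-X)^{-1}\one .
\]
The edges $(k_\nu,k_\nu')$ of the base network have the matrix $DPD$, so \eqref{e:schur} gives $g_N=i\beta$. The rank-one determinant formula gives
\[
\det\big(1-X(1-\tfrac1m\one\one^\top)\big)=\beta\det(1-X).
\]
Finally, solve \eqref{e:core} together with $b=D\cS_0Da$ and $\varsigma=1$. The result is
\[
\cG_o=\psi(o)=\frac{2i}{m\beta}=-\frac2{mg_N}.
\]
Both assertions thus hold exactly at the ideal values.

Apply \eqref{e:smallball} to a common rotation of $D$. The two determinants displayed above are bounded away from zero in probability, uniformly in $\cS_0$. Where they are bounded below, our rational functions are uniformly continuous near the ideal values. This proves both limits. The same computation with $\cS_0=0$ gives $\beta=1$, and hence $mc_o/2\to1$.
\end{proof}

\subsection{The Gaussian Limit}

\begin{proposition}\label{p:gauss}
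Let $s$ be a subsequential limit in law of $s_N$. It can be realized together with a random Nevanlinna function $s^\circ$, having poles $(\lambda_j)$ counted with multiplicity, and with standard Gaussian variables $(\xi_j)$ that are independent of each other and of $s^\circ$, so that
\begin{equation}\label{e:limit}
s=s^\circ-\frac{g'}g,\qquad g(\zeta)=s^\circ(\zeta)+\sum_j\frac{\xi_j^2-1}{\lambda_j-\zeta}.
\end{equation}
Both $s$ and $s^\circ$ obey the bounds of Lemma~\ref{l:moments}. The function $\gamma=-1/g$ is locally bounded in $L^2$ and satisfies
\begin{equation}\label{e:conditional}
\E[\gamma(\zeta)\mid s]=s(\zeta),\qquad\zeta\in\C\setminus\R .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{Choice of parameters.}
Let $m,m',n$ tend to infinity with $N$. By a diagonal argument, we can do this so that the following hold for all $\zeta$ in a countable dense set:
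\begin{itemize}
\item The conclusions of Lemma~\ref{l:hub} hold, and \eqref{e:plant} holds after multiplication by $m$.
\item The planted network is within $o(1)$ in total variation of the unplanted model.
\item The base network with its marked edges is within $o(1)$ in total variation of an unplanted model with $B^\circ=(1-o(1))B$ edges and $m$ independent uniform oriented edges marked.
\end{itemize}
Put $s_N^\circ=i-\partial_\zeta\log\det(1-U^\circ)$. Up to $o(1)$ and a rescaling of $\zeta$ by $B^\circ/B$, this is the function \eqref{e:s} of the base network. Pass to a subsequence along which $(s_N,s_N^\circ,g_N)$ converges in law to $(s,s^\circ,g)$. Taking logarithmic derivatives in Lemma~\ref{l:hub} gives $s=s^\circ-g'/g$. That lemma also shows that $\frac m2\cG_o(\zeta)$ converges jointly to $\gamma(\zeta)$.

The moment bounds pass to the limit by Fatou's lemma. So do the bounds $\E\Im s^\circ\le1$ and $\E\Im g\le1$, which exclude linear terms in the Nevanlinna representations of $s^\circ$ and $g$. The identity \eqref{e:cauchy} holds for $g$ whenever $F$ is also continuous up to $\R$.

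\smallskip\noindent\textbf{Step 2.} \emph{The central limit theorem.}
Let $Z_0$ be the edge matrix of the base network at $\rho=1$. The antiunitary involution $a\mapsto\overline{Z_0a}$ conjugates $U_0^\circ$ to its inverse, and so preserves each eigenspace. Choose an orthonormal eigenbasis $(v_j)$ fixed by it, with $U^\circ_0v_j=e^{-i\lambda_j/B}v_j$ and $|\lambda_j|\le\pi B$. Then
\[
\varphi_j(\nu):=\sqrt{B^\circ}\,\langle u_\nu,v_j\rangle=2\sqrt{B^\circ}\,\Re\big(e^{i\theta_\nu}v_j(k_\nu)\big)
\]
is real. Given the base network, the vectors $(\varphi_j(\nu))_j$, $1\le\nu\le m$, are independent and identically distributed. They have mean zero. Their covariance is the identity, because $\E\,u_\nu u_\nu^*=1/B^\circ$. By \eqref{e:g}, the mass of the representing measure of $g_N$ at $\lambda_j$ is $B/B^\circ$ times
\[
\Big(m^{-1/2}\sum_{\nu=1}^m\varphi_j(\nu)\Big)^2 .
\]

For fixed $T$, the number of $\lambda_j$ in $[-T,T]$ is tight, and
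\[
\sum_{|\lambda_j|\le T}\varphi_j(\nu)^2\le C_T\big(\cP^\circ_{k_\nu k_\nu}(i)+\cP^\circ_{k'_\nu k'_\nu}(i)\big).
\]
By Proposition~\ref{p:UI} and Harnack's inequality, the right side is uniformly integrable. Lindeberg's condition therefore holds in probability. The multivariate central limit theorem shows that the representing measure of $g$ is $\sum_j\xi_j^2\delta_{\lambda_j}$, with $(\xi_j)$ as in the statement.

The series in \eqref{e:limit} converges, because its conditional variance is $2\Im s^\circ(\zeta)/\Im\zeta$. Hence $g$ is given by \eqref{e:limit} up to a real random constant $b$. As $M\to\infty$, the series tends to zero at $\zeta=iM$, and $s^\circ(iM)\to i$. So $g(iM)\to i+b$ in probability. Now \eqref{e:cauchy} with $F(z)=e^{itz}$ gives $\E e^{itb}=1$ for all $t>0$. Thus $b=0$.

\smallskip\noindent\textbf{Step 3.} \emph{A moment bound.}
We have $\Im g(iM)=\sum_j\xi_j^2p_j$, where $0\le p_j\le1/M$ and $\sum_jp_j=\Im s^\circ(iM)$. Suppose that $M\ge16$ and $\Im s^\circ(iM)\ge\frac12$. By concavity of the logarithm,
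\[
\E[e^{-t\Im g(iM)}\mid s^\circ]=\prod_j(1+2tp_j)^{-1/2}\le(1+2t/M)^{-M/4}\le(1+t/8)^{-4}.
\]
Integrating against $t\,dt$ gives $\E[(\Im g(iM))^{-2}\mid s^\circ]\le C$.

In general, let $k\ge0$ be the first integer with $\Im s^\circ(2^kiM)\ge\frac12$. By Lemma~\ref{l:moments}, $\E\,4^k\le C$. Also $\Im g(iM)\ge2^{-k}\Im g(2^kiM)$. Hence
\[
\sup_{M\ge16}\E(\Im g(iM))^{-2}<\infty .
\]
Since $|\gamma|\le1/\Im g$, Harnack's inequality shows that $\gamma$ is locally bounded in $L^2$. It also follows that $\gamma(iM)\to i$ in $L^1$. Finally, take $F(z)=-(z+i\delta)^{-1}$ in \eqref{e:cauchy} and let $\delta\downarrow0$. This gives $\E\gamma(\zeta)=i$.

\smallskip\noindent\textbf{Step 4.} \emph{Proof of} \eqref{e:conditional}.
Let $\Psi\ge0$ be bounded and continuous. We pass to the limit in \eqref{e:plant}, using Fatou's lemma on the first term and Lemma~\ref{l:moments} on the second. For $\zeta\in\C_+$ this yields
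\[
\E[\Psi(s)\Im\gamma(\zeta)]\le\E[\Psi(s)\Im s(\zeta)] .
\]
Equality holds for constant $\Psi$, by Step~3. Applying the inequality to $\sup\Psi-\Psi$, we see that equality always holds. The holomorphic function $\zeta\mapsto\E[\Psi(s)(\gamma(\zeta)-s(\zeta))]$ is thus real, and so it is constant. It tends to zero along $\zeta=iM$. This proves \eqref{e:conditional} on $\C_+$, and reflection gives it on $\C_-$.
\end{proof}

\subsection{The Loop Equations}

\begin{proposition}\label{p:loop}
Every subsequential limit $s$ of $s_N$ satisfies \eqref{e:loop}.
\end{proposition}

\begin{proof}
We use the representation \eqref{e:limit}. Put $\Psi=\prod_ls(\zeta_l)$ and $\Psi_l=\prod_{l'\ne l}s(\zeta_{l'})$. Write $1=g/g$ at $\zeta$, expand the numerator, and apply $\E[(\xi_j^2-1)F]=\E[\xi_j\partial_{\xi_j}F]$. This gives
\begin{equation}\label{e:ibp}
\E\Psi=\E\frac{\Psi s^\circ(\zeta)}{g(\zeta)}+\E\sum_j\frac{\xi_j}{\lambda_j-\zeta}\,\partial_{\xi_j}\frac{\Psi}{g(\zeta)} .
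\end{equation}
All terms are integrable. Indeed, $s$, $s^\circ$, and the series in \eqref{e:limit} have all moments, and $\gamma$ is locally bounded in $L^2$. The sums over $j$ below are controlled by Cauchy's formula and the bound
\[
\frac1{|g(\zeta)g(z)|}\sum_j\frac{\xi_j^2}{|\lambda_j-\zeta||\lambda_j-z|}\le\frac{|\gamma(\zeta)\gamma(z)|^{1/2}}{|\Im\zeta\,\Im z|^{1/2}} .
\]

Since $\gamma'=g'/g^2$ and $s^\circ=s+g'/g$, we have at $\zeta$
\[
\frac{s^\circ}g=-s\gamma+\gamma',\qquad\sum_j\frac{\xi_j}{\lambda_j-\zeta}\,\partial_{\xi_j}\frac1g=-2\gamma' .
\]
Next, $\partial_{\xi_j}s(z)=-2\partial_z\big[\xi_j/((\lambda_j-z)g(z))\big]$. Therefore
\[
\sum_j\frac{\xi_j\,\partial_{\xi_j}s(z)}{(\lambda_j-\zeta)g(\zeta)}
=-2\partial_z\frac{g(\zeta)-g(z)}{(\zeta-z)g(\zeta)g(z)}
=-2\partial_z\frac{\gamma(\zeta)-\gamma(z)}{\zeta-z}.
\]
Substituting into \eqref{e:ibp}, we obtain
\[
\E\big[\Psi\big(\gamma'(\zeta)+s(\zeta)\gamma(\zeta)+1\big)\big]+2\,\E\sum_l\Psi_l\,\partial_{\zeta_l}\frac{\gamma(\zeta)-\gamma(\zeta_l)}{\zeta-\zeta_l}=0 .
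\]
This identity is affine in $\gamma$, and its coefficients are functions of $s$. By \eqref{e:conditional} we may replace $\gamma$ by $s$, which gives \eqref{e:loop}.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{t:main}]
(i) The functions $s_N$ are tight. Every limit point has all moments and an integer-valued representing measure. By Proposition~\ref{p:loop} and Theorem~\ref{t:BH}, the average of $P_G$ over the configuration model converges to $\Sine$.

We next remove the average over $G$. Suppose that for some bounded continuous $F$ and some $\delta>0$, the event
\[
\int F\,dP_G>\int F\,d\Sine+\delta
\]
has probability at least $\delta$ along a subsequence. The average of $P_G$ conditioned on this event is stationary, and it is at most $\delta^{-1}$ times the full average. Any limit point is thus stationary and absolutely continuous with respect to $\Sine$. The process $\Sine$ is ergodic under translations; it is even tail trivial \cite[Theorem~1.1]{ASu}. So the limit point equals $\Sine$, which contradicts the choice of the event. Hence $P_G\to\Sine$ in probability. This remains true after conditioning on $G$ being simple.

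We can therefore choose sets $\mathfrak G_N$ of simple graphs, of proportion $1-o(1)$, such that every sequence $G_N\in\mathfrak G_N$ satisfies Hypothesis~\ref{h:expander} and $P_{G_N}\to\Sine$. The proof of Theorem~\ref{t:lengths} shows that $P_{G_N,\ell}-P_{G_N}\to0$ for all admissible lengths. This proves (i).

(ii) The sum over distinct indices is a continuous function of the configuration. The limit in $T$ is its mean under $P_{G_N,\ell}$. The sum is bounded by $C(\Im s^w(i))^n$, so it is uniformly integrable by Lemma~\ref{l:moments}. Now (ii) follows from (i).

(iii) Choose $\chi\in C_c(\R)$ with $\int\chi=1$. For a configuration $(x_j)$, listed in increasing order, put $F=\sum_j\chi(x_j)\varphi(x_{j+1}-x_j)$. This function is continuous and bounded by $C\Im s^w(i)$. Average $F(\Xi_k)$ over $k\in[0,T]$ and use that the $k_j$ have density $L/\pi$. We find that the limit in (iii) equals $\pi\int F\,dP_{G_N,\ell}$. As in (ii), this converges to $\pi\int F\,d\Sine$, which is the integral of $\varphi$ against the GOE spacing distribution.
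\end{proof}

\begin{thebibliography}{99}
\bibitem{AAT} R.~Abou-Chacra, P.~W.~Anderson, D.~J.~Thouless, \emph{A selfconsistent theory of localization}, J. Phys. C \textbf{6} (1973).
\bibitem{ASW} M.~Aizenman, R.~Sims, S.~Warzel, \emph{Absolutely continuous spectra of quantum tree graphs with weak disorder}, Comm. Math. Phys. \textbf{264} (2006).
\bibitem{AW06} M.~Aizenman, S.~Warzel, \emph{The canopy graph and level statistics for random operators on trees}, Math. Phys. Anal. Geom. \textbf{9} (2006).
\bibitem{AW13} M.~Aizenman, S.~Warzel, \emph{Resonant delocalization for random Schr\"odinger operators on tree graphs}, J. Eur. Math. Soc. \textbf{15} (2013).
\bibitem{AW15} M.~Aizenman, S.~Warzel, \emph{On the ubiquity of the Cauchy distribution in spectral problems}, Probab. Theory Related Fields \textbf{163} (2015).
\bibitem{AISW} N.~Anantharaman, M.~Ingremeau, M.~Sabri, B.~Winn, \emph{Absolutely continuous spectrum for quantum trees}, Comm. Math. Phys. \textbf{383} (2021).
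\bibitem{AS} N.~Anantharaman, M.~Sabri, \emph{Quantum ergodicity on graphs: from spectral to spatial delocalization}, Ann. of Math. \textbf{189} (2019).
\bibitem{ASu} T.~Assiotis, K.~Suzuki, \emph{Sine beta is tail trivial}, arXiv:2610.10849.
\bibitem{BG} F.~Barra, P.~Gaspard, \emph{On the level spacing distribution in quantum graphs}, J. Stat. Phys. \textbf{101} (2000).
\bibitem{BHY} R.~Bauerschmidt, J.~Huang, H.-T.~Yau, \emph{Local Kesten--McKay law for random regular graphs}, Comm. Math. Phys. \textbf{369} (2019).
\bibitem{BBK} G.~Berkolaiko, E.~B.~Bogomolny, J.~P.~Keating, \emph{Star graphs and \v Seba billiards}, J. Phys. A \textbf{34} (2001).
\bibitem{BK} G.~Berkolaiko, P.~Kuchment, \emph{Introduction to Quantum Graphs}, Amer. Math. Soc., 2013.
\bibitem{BSW} G.~Berkolaiko, H.~Schanz, R.~S.~Whitney, \emph{Leading off-diagonal correction to the form factor of large graphs}, Phys. Rev. Lett. \textbf{88} (2002).
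\bibitem{BW} G.~Berkolaiko, B.~Winn, \emph{Relationship between scattering matrix and spectrum of quantum graphs}, Trans. Amer. Math. Soc. \textbf{362} (2010).
\bibitem{BGS} O.~Bohigas, M.-J.~Giannoni, C.~Schmit, \emph{Characterization of chaotic quantum spectra and universality of level fluctuation laws}, Phys. Rev. Lett. \textbf{52} (1984).
\bibitem{Bo} B.~Bollob\'as, \emph{The isoperimetric number of random regular graphs}, European J. Combin. \textbf{9} (1988).
\bibitem{BH} P.~Bourgade, J.~Huang, \emph{Loop equations characterize random matrix statistics}, arXiv:2607.07617.
\bibitem{CS} J.~T.~Chalker, S.~Siak, \emph{Anderson localisation on a Cayley tree: a new model with a simple solution}, J. Phys. Condens. Matter \textbf{2} (1990).
\bibitem{CGK} J.-M.~Combes, F.~Germinet, A.~Klein, \emph{Generalized eigenvalue-counting estimates for the Anderson model}, J. Stat. Phys. \textbf{135} (2009).
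\bibitem{DFS} D.~Damanik, J.~Fillman, S.~Sukhtaiev, \emph{Localization for Anderson models on metric and discrete tree graphs}, Math. Ann. \textbf{376} (2020).
\bibitem{GA} S.~Gnutzmann, A.~Altland, \emph{Universal spectral statistics in quantum graphs}, Phys. Rev. Lett. \textbf{93} (2004).
\bibitem{HHW} Y.~He, J.~Huang, X.~Wang, \emph{Bulk universality of random regular graphs}, arXiv:2610.08127.
\bibitem{HP} P.~D.~Hislop, O.~Post, \emph{Anderson localization for radial tree-like quantum graphs}, Waves Random Complex Media \textbf{19} (2009).
\bibitem{KS97} T.~Kottos, U.~Smilansky, \emph{Quantum chaos on graphs}, Phys. Rev. Lett. \textbf{79} (1997).
\bibitem{KS99} T.~Kottos, U.~Smilansky, \emph{Periodic orbit theory and spectral statistics for quantum graphs}, Ann. Physics \textbf{274} (1999).
\bibitem{LPP} R.~Lyons, R.~Pemantle, Y.~Peres, \emph{Ergodic theory on Galton--Watson trees: speed of random walk and dimension of harmonic measure}, Ergodic Theory Dynam. Systems \textbf{15} (1995).
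\bibitem{OA1} OpenAI, \emph{GOE bulk universality for fixed-degree random regular graphs}, preprint (2026), github.com/openai/math.
\bibitem{OA2} OpenAI, \emph{Fixed-energy universality for weak Anderson disorder on random regular graphs}, preprint (2026), github.com/openai/math.
\bibitem{PW} Z.~Pluha\v r, H.~A.~Weidenm\"uller, \emph{Universal quantum graphs}, Phys. Rev. Lett. \textbf{112} (2014).
\bibitem{Sh} B.~Shapiro, \emph{Quantum conduction on a Cayley tree}, Phys. Rev. Lett. \textbf{50} (1983).
\bibitem{Ta} G.~Tanner, \emph{Unitary-stochastic matrix ensembles and spectral statistics}, J. Phys. A \textbf{34} (2001).
\bibitem{Wo} N.~C.~Wormald, \emph{Models of random regular graphs}, in Surveys in Combinatorics, London Math. Soc. Lecture Note Ser. 267, 1999.
\end{thebibliography}

\end{document}
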